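\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Exp}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[The exact threshold for distributed optimal coloring]{Distributed coloring with few colors:\\ the exact threshold and nearly tight bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\sloppy

\begin{abstract}
We determine, for every sufficiently large $\Delta$, how many colors are needed to color graphs of maximum degree $\Delta$ efficiently in the \textsf{LOCAL} model. A coloring with $\Delta-k$ colors can be found efficiently, whenever one exists, precisely when $\delta=\Delta-(k+1)(k+2)$ is positive. This settles the case left open by Bamas and Esperet. With $\rho=1+\lfloor k/\delta\rfloor$, our randomized algorithm takes $\rho\cdot\Ot((\log\log n)^2)$ rounds, and $O(\rho\log^*n)$ rounds when $\Delta\ge\log^{30}n$. We prove that the factor $\rho$ is necessary. For fixed $\Delta$ the round complexity is $(\log\log n)^{1+o(1)}$ with randomization and $(\log n)^{1+o(1)}$ without.

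The last two bounds come from our second result: the same bounds hold for the Lov\'asz Local Lemma on graphs of bounded degree, under a polynomial criterion. This proves a conjecture of Chang and Pettie up to the $o(1)$ term in the exponent.
\end{abstract}
\maketitle

\section{Introduction}

Coloring a graph of maximum degree $\Delta$ with $\Delta+1$ colors is a basic task in distributed computing, and its algorithms exploit the fact that every partial solution extends. With $\Delta$ colors this fails, and in the \textsf{LOCAL} model the problem needs $\Omega(\log_\Delta n)$ rounds deterministically and $\Omega(\log_\Delta\log n)$ rounds with randomization~\cite{BFH16,CKP19}. How many more colors can be saved before the problem becomes global, and at what cost?

Let $k_\Delta\approx\sqrt\Delta$ be the largest integer $k$ with $(k+1)(k+2)\le\Delta$. In the sequential setting, deciding $c$-colorability is \textsf{NP}-complete for $3\le c<\Delta-k_\Delta$~\cite{EHK98}, and Molloy and Reed~\cite{MR14} proved that it is in \textsf{P} for $c\ge\Delta-k_\Delta$ when $\Delta$ is a large constant. The distributed question was first studied by Bamas and Esperet. Say that an algorithm \emph{solves $c$-coloring} if, given a graph of maximum degree at most $\Delta$, it either finds a $c$-coloring or has some vertex output a subgraph that is not $c$-colorable.

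\begin{thm}[\cite{BE19}]\label{thm:be}
For large $\Delta$ and $c\ge\Delta-k_\Delta+1$, $c$-coloring can be solved in $O((\log\Delta)^{1/12}\log n)$ rounds w.h.p. It requires $\Omega(n/\Delta)$ rounds if $3\le c\le\Delta-k_\Delta-1$, and also if $c=\Delta-k_\Delta$ and $\Delta=(k_\Delta+1)(k_\Delta+2)$.
\end{thm}

Here w.h.p.\ means with probability at least $1-n^{-a}$, for any fixed $a$. The upper bound was recently improved by Flin, Halld\'orsson, Jakob and Maus. We write $\Ot(f)$ for $f\cdot(\log f)^{O(1)}$.

\begin{thm}[\cite{FHJM26}]\label{thm:fhjm}
For large $\Delta$ and $c\ge\Delta-k_\Delta+1$, $c$-coloring can be solved in $\Ot((\log\log n)^4)$ rounds w.h.p., in $O(\log^*n)$ rounds w.h.p.\ if $\Delta\ge\log^{50}n$, and in $\Ot(\log^2n)$ rounds deterministically.
\end{thm}

Two gaps remain. First, unless $\Delta$ is a product of two consecutive integers, neither theorem covers $c=\Delta-k_\Delta$. This is the open problem that concludes~\cite{BE19}. (The lower bound of Theorem~\ref{thm:be} is quoted in~\cite{FHJM26} without its restriction on $\Delta$; we will see that the restriction is essential.) Second, even for fixed $\Delta$, the upper bounds are polynomially larger than the lower bounds. Our main result closes the first gap, and closes the second up to a term $o(1)$ in the exponent.

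\begin{thm}\label{thm:main}
Let $\Delta$ be sufficiently large, let $c=\Delta-k$ with $k\ge0$, and assume that $\delta=\Delta-(k+1)(k+2)\ge1$. Put $\rho=1+\lfloor k/\delta\rfloor$. Then $c$-coloring can be solved
\begin{itemize}
\item[(i)] in $\rho\cdot\Ot((\log\log n)^2)$ rounds w.h.p., and in $\rho\cdot\Ot(\log^2n)$ rounds deterministically;
\item[(ii)] in $O(\rho\log^*n)$ rounds w.h.p., if $\Delta\ge\log^{30}n$;
\item[(iii)] in $(\log\log n)^{1+o(1)}$ rounds w.h.p., and in $(\log n)^{1+o(1)}$ rounds deterministically, if $\Delta$ is fixed.
\end{itemize}
\end{thm}

The condition $\delta\le0$ describes exactly the hard cases of Theorem~\ref{thm:be}, so the threshold is now known for every large $\Delta$. In the range of Theorem~\ref{thm:fhjm} we have $\delta\ge2k+4$ and $\rho=1$. For $k=k_\Delta$ the factor $\rho$ varies between $1$ and about $\sqrt\Delta$, and it cannot be avoided.

\begin{thm}\label{thm:sharp}
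Let $\Delta$, $c$ and $\rho$ be as in Theorem~\ref{thm:main}, and let $n\ge\Delta^6$. An algorithm that $c$-colors all $c$-colorable $n$-vertex graphs of maximum degree at most $\Delta$ takes $\Omega(\rho\log_\Delta n)$ rounds if it is deterministic, and $\Omega(\rho(1+\log_\Delta\log n))$ rounds if it succeeds w.h.p.
\end{thm}

Thus (ii) is tight up to a factor $\log^*n$ (for $n\ge\Delta^6$), and both exponents in (iii) are optimal.

\medskip

Part (iii) needs a faster algorithm for the Lov\'asz Local Lemma. Chang and Pettie~\cite{CP19} conjectured that on graphs of bounded degree, and under a polynomial criterion, this problem can be solved in $O(\log\log n)$ rounds w.h.p. Algorithms with $(\log\log n)^{O(1)}$ rounds are known for bounded degree~\cite{FG17,RG20,GHMN26}, and now for all degrees~\cite{FGHMN26}. Derandomizing them gives $\Ot(\log^2n)$ rounds, a bound described in~\cite{FHJM26} as a barrier for the known methods. Our second result goes below it.

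\begin{thm}\label{thm:lll}
There is an absolute constant $\alpha$ such that for every fixed $d\ge2$, instances of the Lov\'asz Local Lemma with dependency degree at most $d$ and event probabilities at most $d^{-\alpha}$ can be solved in $(\log n)^{1+o(1)}$ rounds deterministically, and in $(\log\log n)^{1+o(1)}$ rounds w.h.p.
\end{thm}

Both exponents are optimal~\cite{BFH16,CKP19}. We are not able to remove the $o(1)$ terms, so the conjecture in its exact form remains open.

\medskip

Section~\ref{sec:prel} collects the tools we use. Theorem~\ref{thm:lll} is proved in Section~\ref{sec:lll}, and Theorems~\ref{thm:sharp} and~\ref{thm:main} in Section~\ref{sec:main}. Section~\ref{sec:conc} discusses what remains open.

\section{Preliminaries}\label{sec:prel}

\subsection{Distributed computing}

In the \textsf{LOCAL} model~\cite{Lin92} the input graph is also the communication network. Rounds are synchronous, and neither message size nor local computation is restricted. Vertices have distinct identifiers of $O(\log n)$ bits, and they know the parameters of the problem and an upper bound $n$ on the number of vertices. We assume throughout that $n$ is large.

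We use two deterministic subroutines that take $O(\log^*n)$ rounds. Linial's algorithm~\cite{Lin92} colors a graph of maximum degree $D$ with $O(D^2)$ colors. Given non-negative edge weights and $\zeta>0$, \emph{weighted defective coloring} (\cite{KS18}, see also~\cite[Lemma~6.1]{GK21}) assigns $O(\zeta^{-2})$ colors to the vertices so that the monochromatic edges carry at most a fraction $\zeta$ of the total weight.

\subsection{Vertex coloring}

An instance of list coloring has \emph{slack $s$} if the size of each list exceeds the degree of its vertex by at least $s$.

\begin{thm}[\cite{Lin92,HKNT22,GG24}]\label{thm:list}
List coloring with slack $1$ can be solved in $\Ot(\log^2n)$ rounds deterministically, in $\Ot((\log\log n)^2)$ rounds w.h.p., and in $O(\log^*n)$ rounds if the maximum degree is fixed. List coloring with slack $\log^8n$ can be solved in $O(\log^*n)$ rounds w.h.p.
\end{thm}

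The last bound is stated in~\cite{HKNT22} for vertices of degree at least $\log^7n$. Our form follows by joining each vertex of low degree to part of a private virtual clique whose lists consist of new colors.

\subsection{Probabilistic tools}

If $X$ is a sum of independent variables with values in $[0,w]$, the Chernoff bounds give $\Pr(X\ge t)\le e^{-t/6w}$ for $t\ge2\Exp X$, and $\Pr(X\le\Exp X/2)\le e^{-\Exp X/8w}$. If $X$ is a function of $m$ independent trials, each of which affects it by at most $2$, McDiarmid's inequality gives $\Pr(X\le\Exp X-t)\le e^{-t^2/2m}$.

A \emph{$(d,p)$-instance} of the Local Lemma consists of a graph $\Gamma$ whose closed neighborhoods have size at most $d$, where $d\ge2$, together with an independent random variable and a bad event $E_v$ at each vertex $v$. The event $E_v$ has probability at most $p$ and is determined by the variables in $N[v]$. A solution is an assignment avoiding all bad events. The usual formulation reduces to this one by handing each variable to one of its events, and conversely the dependency graph of a $(d,p)$-instance is a subgraph of $\Gamma^2$. So polynomial criteria mean the same in both formulations. Note that a ball of radius $r$ in $\Gamma$ has at most $d^r$ vertices.

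\begin{thm}[\cite{FGHMN26,GHK18,GG24}]\label{thm:known}
There is an absolute constant $\alpha_0$ such that, for all $d$, every $(d,d^{-\alpha_0})$-instance can be solved in $(\log\log n)^{O(1)}$ rounds w.h.p., and in $\Ot(\log^2n)$ rounds deterministically.
\end{thm}

The first bound is~\cite[Theorem~1.1]{FGHMN26}. The second follows because the derandomization theorem of~\cite{GHK18}, with the network decomposition of~\cite{GG24}, turns an $r$-round algorithm for a locally checkable problem into a deterministic one with $r\cdot\Ot(\log^2n)$ rounds.

We will run such algorithms with a false value $N$ of $n$. Suppose that the algorithm then takes $T$ rounds, and that each ball of radius $T+2$ has at most $N$ vertices, with distinct identifiers in $\{1,\dots,N\}$. The outputs in $N[v]$ are those produced on a genuine instance with at most $N$ vertices, namely the ball of radius $T+2$ around $v$ with the events on its boundary discarded. So $E_v$ occurs with probability at most the failure probability for size $N$. In particular we have the following.

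\begin{lem}\label{lem:balls}
Suppose that $(d,p)$-instances with at most $N$ vertices can be solved deterministically in $T(N)$ rounds, and let $s$ be large. A $(d,p)$-instance in which every ball of radius $2T(s^3)+4$ has at most $s$ vertices can be solved deterministically in $O(T(s^3)\log^*n)$ rounds.
\end{lem}

\begin{proof}
Color the $(2T(s^3)+4)$-th power of the graph with $O(s^2)$ colors, use the colors as identifiers, and run the algorithm with $N=s^3$.
\end{proof}

\subsection{The dense decomposition}

We use Reed's decomposition~\cite{Ree98}, in the distributed form of~\cite[Lemma~2.6]{BE19} with parameter $\Delta^{0.7}$.

\begin{lem}\label{lem:decompo}
For large $\Delta$, a graph of maximum degree at most $\Delta$ can be partitioned in $O(1)$ rounds into a set of \emph{sparse vertices} and \emph{dense sets} $X_1,X_2,\dots$ such that
\begin{enumerate}
\item $\Delta-8\Delta^{0.7}\le|X_i|\le\Delta+4\Delta^{0.7}$;
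\item at most $8\Delta^{1.7}$ edges leave $X_i$;
\item a vertex lies in $X_i$ if and only if it has at least $3\Delta/4$ neighbors in $X_i$;
\item the neighborhood of a sparse vertex spans at most $\binom\Delta2-\Delta^{1.7}$ edges.
\end{enumerate}
\end{lem}

Dense sets have diameter at most $2$. An edge leaving $X_i$ is called \emph{external}, and its ends are \emph{external neighbors} of each other.

\section{The Local Lemma in graphs of bounded degree}\label{sec:lll}

In this section we prove Theorem~\ref{thm:lll}. Call a quantity \emph{small} if it is at most $(\log n)^{o(1)}$. The main tool is the following balancing lemma, which is proved at the end of the section.

\begin{lem}\label{lem:balance}
Consider a bipartite network of maximum degree $D$, with at most $n$ \emph{items} on one side and at most $n$ \emph{rows} on the other. For each row $v$ and item $i$ let $b_{vi}$ be a real number, equal to zero unless $v$ and $i$ are adjacent, such that $|b_{vi}|\le\log^{-2}n$ and $\sum_i|b_{vi}|\le1$. If $1/\eps$ and $\log D$ are small, then signs $\sigma_i\in\{-1,1\}$ with $\sum_ib_{vi}\sigma_i\le\eps$ for all $v$ can be computed deterministically in $(\log n)^{1+o(1)}$ rounds.
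\end{lem}

It will be used to steer the classical \emph{freezing procedure}~\cite{Bec91,PT09,FG17}, which we now describe. Take a $(d,p)$-instance on $\Gamma$, put $\theta=d^{-\alpha_0}/2$, and assume that $2p\le\theta$. Color $\Gamma^2$ with $O(d^4)$ colors, so that no event depends on two variables of the same color.

We first replace each variable by $h=O(\log(d/p))$ fair bits. One color after another, each vertex replaces the law of its variable by the uniform law on a multiset of $2^h$ values, in such a way that the probability of each of the at most $d$ events depending on it changes by at most $p/d$. By Hoeffding's inequality, a random multiset does this with positive probability. In the end every event has probability at most $2p$.

We then fix the bits in $L=O(hd^4)$ steps, one for each color and each bit position. Let $q_v$ be the probability of $E_v$ given the bits fixed so far. As soon as $q_v>\theta$, the vertex $v$ becomes \emph{dangerous} and all unfixed bits in $N[v]$ are \emph{frozen}. Each step fixes those of its bits that are not frozen. An event sees at most one bit fixed per step, so $q_v$ at most doubles, and $q_v\le2\theta$ at all times.

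Let $\Gamma^*$ be the subgraph induced by the vertices at distance at most $2$ from a dangerous vertex at the end. The events outside $\Gamma^*$ are determined and have $q_v<1$, so they are avoided. What remains is a $(d,d^{-\alpha_0})$-instance on $\Gamma^*$.

\begin{proof}[Proof of Theorem~\ref{thm:lll}]
We begin with a deterministic algorithm for $(d,d^{-\alpha_0})$-instances, with $d$ fixed. Put
\[
r=\lceil(\log\log n)^3\rceil\qquad\text{and}\qquad n_0=\lceil\log n\rceil^{r}.
\]
For size $n_0$, the randomized algorithm of Theorem~\ref{thm:known} takes $R=(\log\log\log n)^{O(1)}$ rounds and fails with probability at most $1/n_0$. Consider its execution on $\Gamma$ with $N=n_0$, the identifiers being a coloring of $\Gamma^{2R+4}$ with $d^{O(R)}\le n_0$ colors. Take the random strings of the vertices as new variables, and ``the output lies in $E_v$'' as the new bad event at $v$. This is a $(d',1/n_0)$-instance on $\Gamma'=\Gamma^{R+1}$, where $d'=d^{R+1}$ is small, and any solution of it yields a solution of the original instance.

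Apply the freezing procedure to the new instance, with $\theta=(d')^{-\alpha_0}/2$. The number $L$ of steps is small. For each vertex $v$ let $Z_v=\sum_u q_u/\theta$, where $u$ ranges over the ball of radius $r+2$ around $v$ in $\Gamma'$. Initially $Z_v\le4(d')^{r+2+\alpha_0}/n_0\le1$. We choose the bits so that after $t$ steps
\[
Z_v\le W_t:=2d'\log^2n\cdot(1+1/L)^t\qquad\text{for all }v.
\]
View the bits of the next step as signs $\sigma_i$. Each $q_u$ depends on at most one of them, and changes by $\pm x$ for some $0\le x\le q_u$ according to that sign. Hence $Z_v$ changes by $W_t\sum_ib_{vi}\sigma_i$, where $\sum_i|b_{vi}|\le Z_v/W_t\le1$. A bit affects at most $d'$ events, so $|b_{vi}|\le2d'/W_t\le\log^{-2}n$. Lemma~\ref{lem:balance}, with $\eps=1/L$ and $D=(d')^{r+3}$, provides signs that maintain the bound. A round of the bipartite network costs $O(rR)$ rounds of $\Gamma$, so the $L$ steps take $(\log n)^{1+o(1)}$ rounds in total.

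In the end each ball of radius $r+2$ contains at most $W_L\le2ed'\log^2n$ dangerous vertices. So each ball of radius $r$ of the remaining instance has at most $s=\log^3n$ vertices. The deterministic algorithm of Theorem~\ref{thm:known} has $T(s^3)=(\log\log n)^{2+o(1)}$, so $2T(s^3)+4\le r$, and Lemma~\ref{lem:balls} finishes in a small number of rounds.

\smallskip

For the randomized bound, take a $(d,p)$-instance with $p=d^{-\alpha_0-14}$ and apply the freezing procedure directly, with random bits. This takes $O(\log^*n)$ rounds. Let $U$ be a set of vertices at pairwise distance at least $3$. Each bit affects at most one factor of $\prod_{v\in U}q_v$, so this product is a martingale. A dangerous vertex keeps $q_v>\theta$, and therefore all of $U$ becomes dangerous with probability at most $(2p/\theta)^{|U|}\le d^{-12|U|}$.

Suppose that a component of $\Gamma^*$ has more than $d^4t$ vertices. Among the dangerous vertices within distance $2$ of it, take a maximal set at pairwise distance at least $3$. Every vertex of the component is within distance $4$ of this set, so the set has more than $t$ elements and is connected in $\Gamma^9$. There are at most $n(ed^9)^t$ connected sets of size $t$ in $\Gamma^9$. By the union bound, w.h.p.\ all components of $\Gamma^*$ have $O(\log n)$ vertices. Lemma~\ref{lem:balls} and the deterministic algorithm above solve them in $(\log\log n)^{1+o(1)}$ rounds.
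\end{proof}

We now turn to Lemma~\ref{lem:balance}. Write $a_{vi}=|b_{vi}|$, and for a set $J$ of items write $a_v(J)=\sum_{i\in J}a_{vi}$. The plan is to split most items into about $\log n$ batches that are light in \emph{every} row, and then to sign one batch at a time. The next lemma produces one batch. Its tools, a high-moment potential and pairwise rounding through defective colorings, come from the literature on local rounding~\cite{Har19,GK21,FGGKR23,GGR23}.

\begin{lem}\label{lem:batch}
In the setting of Lemma~\ref{lem:balance}, let $\beta=\eps^3/\ln n$ with $\eps\le1$. Given a set $I$ of items with weights $u_i\ge0$, one can compute in a small number of rounds a set $J\subseteq I$ such that $a_v(J)\le\beta$ for all $v$, and $u(J)\ge\beta u(I)/12$.
\end{lem}

\begin{proof}
Put $m=\lceil\log_2(100D/\beta)\rceil$, $\eta=1/(8m^3)$ and $\gamma_t=(1-\eta)^t$. Let $\tau$ be the least integer with $\gamma_\tau\le\beta/3$, and write $\gamma=\gamma_\tau$. Then $m$ is small, $\tau\le m/\eta$, $\gamma\ge\beta/6$, and $a_{vi}\le\eta^2\gamma/2$.

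We construct sets $I=J_0\supseteq J_1\supseteq\dots\supseteq J_\tau$. Let $U_v$ be the total weight of the items of $I$ adjacent to $v$, and at time $t$ put
\[
y_v=1+a_v(J_t)/\gamma_t,\qquad\phi_v=U_v(y_v/4)^m,\qquad\Phi_t=\sum_v\phi_v.
\]
Note that $\Phi_0\le D2^{-m}u(I)\le\beta u(I)/100$. With $\kappa=4m^2\eta^2$, we will ensure that
\[
\Theta_t=u(J_t)/\gamma_t-(1+\kappa)^{\tau-t}\Phi_t/\gamma
\]
never decreases. Since $(1+\kappa)^\tau\le2$, this gives $u(J_\tau)-\Phi_\tau\ge\gamma u(I)-2\Phi_0\ge\beta u(I)/12$. A row with $a_v(J_\tau)>\beta$ has $y_v>4$, and so $\phi_v\ge U_v$. Deleting from $J_\tau$ all items adjacent to such rows thus costs weight at most $\Phi_\tau$, and leaves the required set $J$.

To pass from $J_t$ to $J_{t+1}$, let $z_i\in\{0,1\}$ indicate that $i\in J_t$ is deleted. Then $y_v$ is multiplied by $1+\xi_v$, where
\[
\xi_v=\sum_{i\in J_t}\omega_{vi}(\eta-z_i)\qquad\text{and}\qquad\omega_{vi}=\frac{a_{vi}}{\gamma_{t+1}y_v}.
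\]
We have $\sum_i\omega_{vi}\le2$ and $\omega_{vi}\le\eta^2/2$. For every choice of $z$ we have $-1\le\xi_v\le2\eta\le1/m$, so by Taylor's formula
\[
\Phi_{t+1}\le\Phi_t+\sum_v\phi_v\,(m\xi_v+2m^2\xi_v^2).
\]
Give each pair of distinct items $i,i'$ the weight $\sum_v\phi_v\omega_{vi}\omega_{vi'}$. These weights sum to at most $2\Phi_t$. Compute a weighted defective coloring with $\zeta=\eta^2/4$. In the expansion of $\sum_v\phi_v\xi_v^2$, the diagonal terms contribute at most $\eta^2\Phi_t$, and so do the monochromatic pairs. Hence
\[
\Phi_{t+1}\le(1+\kappa)\Phi_t+\Pi(z),
\]
where $\Pi$ is a linear combination of terms $\eta-z_i$, and of products $(\eta-z_i)(\eta-z_{i'})$ in which $i$ and $i'$ have different colors and a common adjacent row.

If the $z_i$ are independent with mean $\eta$, then
\[
f(z)=u(J_{t+1})/\gamma_{t+1}-(1+\kappa)^{\tau-t-1}\Pi(z)/\gamma
\]
has expectation $u(J_t)/\gamma_t$. The function $f$ is affine in the variables of any one color, with coefficients that can be computed in two rounds. So we can fix the variables one color at a time without decreasing the conditional expectation of $f$. This gives $f(z)\ge u(J_t)/\gamma_t$, and hence $\Theta_{t+1}\ge\Theta_t$. The total number of rounds is $O(\tau(\eta^{-4}+\log^*n))$, which is small.
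\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:balance}]
We may assume $\eps\le1$, and it is enough to obtain the bound $O(\eps)$. Let $\beta=\eps^3/\ln n$. We construct disjoint batches $J_1,J_2,\dots$ as follows. Let $I$ be the set of items not yet in a batch. Put $\Psi_v=2^{a_v(I)/\beta}$ if $a_v(I)>\eps$, and $\Psi_v=0$ otherwise. The next batch $J$ is given by Lemma~\ref{lem:batch} with $u_i=\sum_v\Psi_va_{vi}$. Since $a_v(J)\le\beta$, removing $J$ from $I$ multiplies $\Psi_v$ by at most $1-a_v(J)/2\beta$. Moreover
\[
\sum_v\Psi_va_v(J)=u(J)\ge\frac{\beta}{12}u(I)\ge\frac{\beta\eps}{12}\sum_v\Psi_v.
\]
So $\sum_v\Psi_v$, which starts at no more than $n2^{1/\beta}$, is multiplied by at most $1-\eps/24$. After $T=O(\eps^{-4}\log n)$ batches it is less than $1$, which means that $a_v(I)\le\eps$ for all $v$. The items left in $I$ can then be signed arbitrarily.

We sign the batches in order. Let $\lambda=(\ln n)/\eps$ and $\Lambda_v=\exp(\lambda\sum_ib_{vi}\sigma_i)$, where the sum is over the items of the batches already signed. Each item $i$ of the next batch $J$ chooses its sign so that $\sigma_i\sum_v\Lambda_vb_{vi}\le0$. The exponent of $\Lambda_v$ changes by some $x_v$ with $|x_v|\le\lambda\beta=\eps^2$, and $\sum_v\Lambda_vx_v\le0$. As $e^x\le1+x+x^2$ for $|x|\le1$, the sum $\sum_v\Lambda_v$ is multiplied by at most $1+\eps^4$. Its final value is at most $n\exp(\eps^4T)=n^{O(1)}$. So the batches contribute $O(\ln n)/\lambda=O(\eps)$ to each row. Each of the $T$ batches takes a small number of rounds.
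\end{proof}

\section{Coloring with almost $\Delta$ colors}\label{sec:main}

In this section $\Delta,k,c,\delta,\rho$ are as in Theorem~\ref{thm:main}, and $G$ has maximum degree at most $\Delta$. We will often use that
\begin{equation}\label{eq:basic}
k+1<\sqrt\Delta,\qquad(k+1)^2=c-1-\delta,\qquad(k+1)/\delta\le\rho.
\end{equation}

\subsection{Reducers}

A \emph{reducer} consists of a clique of size $c-1$ and a stable set of size $k+2$, with all edges between them. (These are the $c$-reducers of~\cite{MR14} with the largest possible stable set.) The vertices of the clique have no further neighbors, and each vertex of the stable set has at most $k+1$. In every $c$-coloring the stable set is monochromatic. Hence \emph{expanding} a vertex, that is, replacing it by a reducer and sharing its edges among the stable set, does not change whether a graph is $c$-colorable.

Reducers can be nested, and $\rho$ measures how deeply. We first use this for the lower bound.

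\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $j=\rho-1$, so that $j\delta\le k$. Given a vertex $v_0$ of degree $c$ and an edge $f$ incident to it, we \emph{stretch $v_0$ along $f$} as follows. For $i=1,\dots,j$, the vertex $v_{i-1}$ has degree $c+(i-1)\delta$, and we expand it into a clique $C_i$ and a stable set $S_i\cup\{v_i\}$. The vertex $v_i$ receives $f$ and $i\delta$ other edges, chosen among the edges to $C_{i-1}$ if $i\ge2$. By~\eqref{eq:basic} there remain $(k+1)^2$ edges, and each vertex of $S_i$ receives $k+1$ of them. Now $v_i$ has degree $c+i\delta\le\Delta$, and the maximum degree is still at most $\Delta$.

Call $C_i\cup S_i$ layer $i$, add $v_j$ to layer $j$, and call the rest of the graph layer $0$. Every edge other than $f$ joins layers whose indices differ by at most $2$. So a path avoiding $f$ from $v_j$ to layer $0$ has length at least $j/2$. Stretching adds $j\Delta$ vertices. All the graphs below are padded with isolated vertices to reach size $n$. Consider an algorithm with $r$ rounds.

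Take two disjoint edges $f,f'$ of $K_{c+1}$, and obtain $G^*$ by stretching both ends of $f$ along $f$. Then $G^*$ is not $c$-colorable, while $G^*-f$ and $G^*-f'$ are. The edges $f$ and $f'$ are at distance at least $j/2$. If $2r+1<j/2$, then for each edge of $G^*$ there is one of the two graphs $G^*-f$, $G^*-f'$ in which both its ends have the same view as in $G^*$. With the same identifiers and random bits, the algorithm therefore cannot succeed on both. This gives $r=\Omega(\rho)$, a bound which is trivial when $\rho$ is bounded.

Next let $T$ be a $c$-regular graph on $N\le n/\Delta^3$ nodes. Replace each node by a copy of $K_c$, with one vertex for each incident edge. The resulting graph $G_0$ is $c$-colorable by Brooks' theorem. Obtain $G$ by stretching each vertex of $G_0$ along its edge of $T$. Then $G$ is $c$-colorable and has at most $n$ vertices, and $r$ rounds in $G$ can be simulated by $O(1+r/\rho)$ rounds in $T$.

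A $c$-coloring of $G$ gives a $c$-coloring of $G_0$. Let each node of $T$ orient outwards the edge at its vertex of color $1$. No edge is claimed twice, so this is a sinkless orientation of $T$. Finding one needs $\Omega(\log_cN)$ rounds deterministically and $\Omega(\log_c\log N)$ rounds w.h.p.~\cite{BFH16,CKP19}. As $n/\Delta^3\ge\sqrt n$, these bounds on $1+r/\rho$, together with $r=\Omega(\rho)$, prove the theorem.
\end{proof}

For the upper bound we contract all nested reducers at once. Define the \emph{cells} of $G$ recursively. A single vertex is a cell of weight $0$. Suppose that $B_1,\dots,B_{k+2}$ are disjoint cells with no edges between them, and that $C$ is a clique of $c-1$ other vertices, each having a neighbor in every $B_j$. Then $B=C\cup\bigcup_jB_j$ is a cell of weight $w(B)=1+\sum_jw(B_j)$. The weight is well defined, since $|B|=1+\Delta w(B)$.

\begin{lem}\label{lem:cells}
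Let $B$ be a cell.
\begin{itemize}
\item[(a)] $G[B]$ is $c$-colorable, and in each of its $c$-colorings the vertices with a neighbor outside $B$ all have the same color.
\item[(b)] At most $\Delta-\delta w(B)$ edges leave $B$, and $G[B]$ has diameter at most $\min\{2w(B),4\rho+2\}$.
\end{itemize}
Moreover, the maximal cells partition $V(G)$, and the graph $H$ obtained by contracting them has maximum degree at most $\Delta$ and no reducer.
\end{lem}

\begin{proof}
We use induction, with $B=C\cup\bigcup_jB_j$ as above. The vertices of $C$ have $\Delta$ neighbors in $B$, and so none outside. In a $c$-coloring, the common color of the boundary of $B_j$ is the one color missing from $C$. Conversely, colorings of the $B_j$ can be permuted to agree on their boundaries and then extended to $C$. This proves (a).

The number of edges leaving $B$ is at most
\[
\sum_j\big(\Delta-\delta w(B_j)-(c-1)\big)=(k+2)(k+1)-\delta\sum_jw(B_j)=\Delta-\delta w(B).
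\]
Each summand is non-negative, so $w(B_j)\le\rho$. Two vertices of $B$ are at distance at most $2w(B_i)+2+2w(B_j)$ for some $i\ne j$. This proves (b).

Now start with the partition of $V(G)$ into single vertices. As long as the quotient graph contains a reducer, merge its $\Delta+1$ parts. All parts remain cells: by (b) the quotient has maximum degree at most $\Delta$, and the parts in the clique of a reducer, having degree $\Delta$, are single vertices. The family $\mathcal L$ of all parts that ever appear is laminar. It suffices to show that every cell $B$ belongs to $\mathcal L$, for then the final parts are the maximal cells.

By induction the sets $B_j$ belong to $\mathcal L$, as do the sets $\{z\}$ with $z\in C$. They cannot all be final parts, since they form a reducer. Consider the first merge involving one of them, say $Y$. Let $C'$ be its clique and $B'$ its result. The set $Y$ is adjacent to at least $c-2$ vertices of each of $C$ and $C'$, and at most $\Delta$ edges leave it. So there is a vertex $z\in C\cap C'$, and $B'$ is the union of $\{z\}$ and the current parts adjacent to $z$. By the choice of the merge, each of these parts is a vertex of $C$ or lies inside some $B_j$, so $B'\subseteq B$. On the other hand $B'$ contains $C$ and meets every $B_j$, so by laminarity it contains every $B_j$. Thus $B=B'\in\mathcal L$.
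\end{proof}

Whether $B$ is a cell depends only on $G[B]$. So each vertex finds its maximal cell in $O(\rho)$ rounds, and a round of $H$ can be simulated by $O(\rho)$ rounds of $G$. By (a), a $c$-coloring of $H$ gives one of $G$, and a subgraph of $H$ that is not $c$-colorable gives one of $G$. It remains to treat $H$.

\subsection{Overview of the proof of Theorem~\ref{thm:main}}

We color each dense set of $H$ on its own, and contract the color classes. The dense set becomes a clique, in which almost all vertices have few external neighbors. At most one vertex of the clique, the \emph{hard} vertex, has nearly $\Delta$ external neighbors. Since $H$ has no reducer and $\delta\ge1$, it has at most $c-2$ of them, so it can afford to give up one color.

We therefore set aside a color $0$, and color everything except the hard vertices. Each hard vertex then takes a color from another vertex of its clique, which takes a color from a third one, and so on. After three moves the uncolored vertices lie in a stable set prepared in advance, and they all receive color $0$.

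The random steps all follow one scheme, which we describe now. Call an event \emph{rare} if its probability is $\exp(-\Omega(\Delta^{0.05}))$. A union of $\Delta^{O(1)}$ rare events is rare. A step has \emph{demands} and \emph{constraints}. There are $\Delta^{O(1)}$ of them at each vertex, and each can be checked in $O(1)$ rounds. An \emph{attempt} on a set $Z$ of demands is a randomized procedure with $O(1)$ rounds, which acts only within distance $O(1)$ of $Z$ and never spoils a demand already met. The constraints limit what a single attempt does. They remain true when part of the attempt is undone, and they hold wherever nothing is done nearby.

For each step we will check that, in an attempt on any set $Z$, it is rare for a given demand of $Z$ to fail or for a given constraint to be violated. We check this both for a first attempt, and for a second attempt made after a first one, possibly partly undone, that respects the constraints. We then say that the step can be done \emph{in two attempts}.

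\begin{lem}\label{lem:two}
In a network of maximum degree $O(\Delta)$, a step that can be done in two attempts takes $\Ot((\log\log n)^2)$ rounds w.h.p., or $\Ot(\log^2n)$ rounds deterministically. It takes $O(1)$ rounds w.h.p.\ if $\Delta\ge\log^{30}n$. For fixed $\Delta$ it takes $(\log\log n)^{1+o(1)}$ rounds w.h.p., or $(\log n)^{1+o(1)}$ rounds deterministically.
\end{lem}

\begin{proof}
Finding a successful attempt is a $(d,p)$-instance with $d=\Delta^{O(1)}$ and $p\le\exp(-\Delta^{0.04})$, which satisfies any fixed polynomial criterion for large $\Delta$. The deterministic bounds follow by solving this instance for a single attempt on all demands, using Theorem~\ref{thm:known} or Theorem~\ref{thm:lll}.

For the randomized bounds, make a random attempt on all demands, and mark the vertices where a demand fails or a constraint is violated. If $\Delta\ge\log^{30}n$, then w.h.p.\ there are no marks. Otherwise, undo the attempt within a suitable constant distance of the marks, so that all constraints hold. The unmet demands are close to marks, and so is the instance describing a second attempt on them. Marks are rare and depend on the random choices within constant distance. So by the shattering lemma for procedures with $O(1)$ rounds~\cite{FG17,GHMN26}, w.h.p.\ the components of this instance have $\Delta^{O(1)}\log n=(\log n)^{O(1)}$ vertices. We finish with Lemma~\ref{lem:balls} and the same two deterministic algorithms.
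\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Apply Lemma~\ref{lem:decompo} to $H$. If some dense set induces a graph that is not $c$-colorable, we output the corresponding subgraph of $G$. Assume from now on that this does not happen.

\begin{lem}\label{lem:classes}
Each dense set $X$ can be partitioned into at most $c$ stable sets, called \emph{classes}, so that all but at most $10\Delta^{0.7}$ vertices are singleton classes, and at most one class has more than $0.99\Delta$ external edges. If there is such a class $B$, then
\begin{itemize}
\item[(a)] there are exactly $c$ classes, $|B|\le k+1$, and each vertex of $B$ has a neighbor in every other class; in particular $B$ has at most $c-1-\delta$ external edges;
\item[(b)] each singleton has at least $c-2+|B|$ neighbors in $X$, and at most $\sqrt\Delta/50$ external neighbors.
\end{itemize}
\end{lem}

\begin{proof}
A vertex of $X$ has at most $\Delta/4$ external edges. If $|X|\le c$ we use singletons. Otherwise take a partition into exactly $c$ non-empty stable sets that minimizes the sum of the squares of their sizes. At most $2(|X|-c)\le10\Delta^{0.7}$ vertices are not singletons. Suppose that a class $B$ has more than $0.99\Delta$ external edges. Its size $b$ is then at least $4$.

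A vertex in a class of size $s$ has a neighbor in every class of size at most $s-2$, for otherwise we could move it there. Also, each singleton has a neighbor in every other class of size $1$ or $2$. Otherwise we could merge these two classes and split one vertex off $B$, changing the sum by at most $4-(2b-2)<0$. Consequently each singleton has at least $c-1+\sum(|B'|-1)$ neighbors in $X$, the sum being over the classes $B'$ of size at least $3$. Hence
\begin{equation}\label{eq:excess}
\sum_{|B'|\ge3}(|B'|-1)\le k+1.
\end{equation}

Let $j$ be the number of classes other than $B$ of size at least $b-1$. Each vertex of $B$ has neighbors in at least $c-1-j$ classes, so $B$ has at most $b(k+1+j)$ external edges. By~\eqref{eq:excess} we have $(b-1)+j(b-2)\le k+1$, and in particular $bj\le2(k+1)$. If $j\ge1$, then $b\le(k+4)/2$, and $B$ has at most $\Delta/2+O(\sqrt\Delta)$ external edges, a contradiction. So $j=0$. Thus $B$ is the unique largest class, each of its vertices has a neighbor in every other class, and it has at most $b(k+1)$ external edges.

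By~\eqref{eq:excess} we have $b\le k+2$. Suppose that equality holds. Then no other class has size at least $3$, and each singleton has exactly one neighbor in each class of size $2$. But any two vertices of $X$ have a common neighbor among the singletons, since each is adjacent to at least $3\Delta/4-10\Delta^{0.7}$ of them. So there is no class of size $2$, and $X$ is a reducer, which is impossible. Hence $b\le k+1$, and (a) follows from~\eqref{eq:basic}.

Finally, $b(k+1)>0.99\Delta$ gives $b>0.99\sqrt\Delta$. A singleton has at least $c-2+b$ neighbors in $X$, and so at most $k+2-b\le\sqrt\Delta/50$ external neighbors.
\end{proof}

Let $H'$ be obtained from $H$ by contracting each class and completing the classes of each $X_i$ into a clique $K_i$. It has maximum degree at most $2\Delta$, it can be simulated in $H$ with constant overhead, and it suffices to color it.

The \emph{core} $A_i\subseteq K_i$ consists of the singletons with at most $\Delta^{0.85}$ external edges in $H$. By Lemmas~\ref{lem:decompo} and~\ref{lem:classes},
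\[
|A_i|\ge\Delta-9\Delta^{0.85}\qquad\text{and}\qquad|K_i\setminus A_i|\le9\Delta^{0.85}.
\]
A class with more than $0.99\Delta$ external edges is \emph{hard}, and so is its clique. The vertices of $K_i$ that are neither hard nor in the core are \emph{easy}. For a sparse vertex $v$, let $N_v$ be its set of non-hard neighbors in $H'$, and call $v$ \emph{needy} if $|N_v|\ge\Delta-3\sqrt\Delta$.

The colors are $0,1,\dots,c-1$, and the non-zero ones are called \emph{ordinary}. Fix three disjoint sets $P_1,P_2,Q$ of $\lfloor\Delta/1000\rfloor$ ordinary colors each, and let $P=P_1\cup P_2$. A color is \emph{blocked} at a vertex of $K_i$ if it appears on an external neighbor.

\begin{lem}\label{lem:slack}
In two attempts, some non-hard vertices can be properly colored from $P$ so that
\begin{itemize}
\item[(a)] for each needy $v$, at least $\Delta^{0.55}$ colors appear at least twice in $N_v$;
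\item[(b)] each color is blocked at no more than $0.991\Delta$ vertices of each core.
\end{itemize}
\end{lem}

\begin{proof}
A non-hard vertex outside $K_i$ is \emph{$i$-heavy} if it has at least $\Delta^{0.95}$ neighbors in $A_i$. Obtain $F$ from $H'$ by deleting the hard vertices and joining, for each $i$, any two $i$-heavy vertices. There are at most $8\Delta^{0.75}$ $i$-heavy vertices, and a vertex is heavy for at most $\Delta^{0.05}$ indices. So each vertex gains at most $8\Delta^{0.8}$ neighbors, core vertices gain none, and $F$ has maximum degree at most $2\Delta$.

We claim that for each needy $v$, the set $N_v$ contains at least $\Delta^{1.6}$ non-edges of $F$. Suppose first that $|N_v\cap K_i|\ge\Delta^{0.95}/2$ for some $i$. Then $|N_v\cap A_i|\ge\Delta^{0.95}/3$, and $|N_v\setminus K_i|\ge\Delta/5$ by Lemma~\ref{lem:decompo}(3). Core vertices have at most $\Delta^{0.85}$ external neighbors, so the claim follows.

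Suppose now that there is no such $i$. Call $u\in N_v$ \emph{special} if it is heavy or belongs to some $K_i$. In $F$, a vertex $u\in K_i$ has at most $\Delta^{0.95}/2+0.99\Delta+8\Delta^{0.8}$ neighbors in $N_v$, and a heavy sparse vertex has at most $\Delta-\Delta^{0.95}/2+8\Delta^{0.8}$. So each special vertex has at least $\Delta^{0.95}/3$ non-neighbors in $N_v$, which proves the claim if there are at least $\Delta^{0.7}/4$ special vertices. If there are fewer, then $N_v$ has at least $\Delta-\Delta^{0.7}/3$ other vertices. On these $F$ coincides with $H$, so by Lemma~\ref{lem:decompo}(4) they contain at least $\Delta^{1.7}/2$ non-edges. This proves the claim.

The demands are the conditions in (a). In attempt $j\in\{1,2\}$ on a set $Z$ of needy vertices, each uncolored vertex of $\bigcup_{v\in Z}N_v$ independently picks at most one color, each color of $P_j$ having probability $1/(100\Delta)$. It keeps the color if no neighbor in $F$ picks the same one. There are two kinds of constraints on the vertices colored in the attempt.
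\begin{itemize}
\item For all $i$ and $x$, at most $\Delta/1000$ edges join $A_i$ to those of color $x$ that lie outside $K_i$ and are not $i$-heavy.
\item For each needy $v$, they meet at most half of the non-edges of $F$ in $N_v$.
\end{itemize}
The first quantity is bounded by a sum of independent terms of size at most $\Delta^{0.95}$ and of total mean at most $\Delta^{0.7}$. The second is bounded by a sum of independent terms of size at most $\Delta$, whose mean is at most $2\cdot10^{-5}$ times the number of non-edges. So violations are rare. The first constraint implies (b): each color is used in only one attempt, at most one $i$-heavy vertex has it, and that vertex has at most $0.99\Delta$ neighbors in $A_i$.

Let $v\in Z$. At the start of either attempt, the uncolored vertices of $N_v$ contain at least $\Delta^{1.6}/2$ non-edges. Let $Y$ be the number of colors picked by exactly two vertices of $N_v$, these two being non-adjacent in $F$. Then
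\[
\Exp Y\ge\tfrac12\Delta^{1.6}\,|P_j|\,(100\Delta)^{-2}\big(1-\tfrac1{100\Delta}\big)^{\Delta}=\Omega(\Delta^{0.6}),
\]
and by McDiarmid's inequality $Y<\Exp Y/2$ is rare. Condition on the picks in $N_v$. A color counted by $Y$ is kept by its pair unless one of at most $4\Delta$ vertices outside $N_v$ picks it. Different colors need different such vertices, so any $t$ given colors are all lost with probability at most $25^{-t}$. Hence at least half of the $Y$ colors are lost with probability at most $2^Y25^{-Y/2}=(2/5)^Y$. So the demand of $v$ rarely fails.
\end{proof}

\begin{lem}\label{lem:match}
Let $H'$ be partially colored. For each $i$, let $U_i\subseteq A_i$ be a set of uncolored vertices and $Q_i$ a set of $|U_i|$ colors not used on $K_i$, each of them unblocked at $\Delta/2000$ or more vertices of $U_i$. In two attempts, the coloring can be extended by giving the colors of $Q_i$ to $U_i$ for all $i$, so that each color becomes blocked at no more than $2\Delta^{0.9}$ additional vertices of each core.
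\end{lem}

\begin{proof}
Demand $i$ is that $U_i$ be colored, and an attempt is undone one whole set $U_i$ at a time. The constraints say that an attempt blocks each color at no more than $\Delta^{0.9}$ additional vertices of each core.

In an attempt on $Z$, each $u\in U_i$ with $i\in Z$ draws a list that contains each color of $Q_i$ independently with probability $\Delta^{-0.95}$. A pair $(u,x)\in U_i\times Q_i$ is \emph{free} if no external neighbor of $u$ has $x$ as its color or in its list. If the free pairs $(u,x)$ with $x$ in the list of $u$ contain a perfect matching, then $U_i$ is colored accordingly. The coloring remains proper.

It is rare that a given list has more than $2\Delta^{0.05}$ colors. The number of external edges from a given core to vertices whose list contains $x$ is a sum of independent terms of size at most $\Delta^{0.85}$ and of total mean at most $8\Delta^{0.75}$, so it rarely exceeds $\Delta^{0.9}$. This handles the constraints. It also shows that, outside a rare event depending only on the lists drawn outside $K_i$, each $u\in U_i$ is free with all but at most $2\Delta^{0.9}$ colors of $Q_i$, and each color of $Q_i$ is free with at least $\Delta/2000-2\Delta^{0.9}\ge\Delta/4000$ vertices of $U_i$.

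Condition on such outside lists, and let $N=|U_i|\ge\Delta/2000$. If there is no perfect matching, Hall's theorem gives non-empty sets $I\subseteq U_i$ and $J\subseteq Q_i$ with $|I|+|J|=N+1$ such that no free pair of $I\times J$ is drawn. Let $j=\min\{|I|,|J|\}$. If $|J|\ge\Delta/8000$, then $I\times J$ contains at least $|I||J|/2\ge jN/4$ free pairs. Otherwise $|U_i\setminus I|<\Delta/8000$, so each color of $J$ is free with at least $\Delta/8000$ vertices of $I$. In both cases there are at least $j\Delta/8000$ free pairs. The probability of failure is therefore at most $\sum_{j\ge1}2\Delta^{2j}\exp(-j\Delta^{0.05}/8000)$, as required.
\end{proof}

\begin{lem}\label{lem:reservoir}
Suppose that color $0$ is not used on hard cliques, and is blocked at no more than $2\Delta^{0.9}$ vertices of each core. In two attempts one can find, for each hard clique $K_i$, a set $R_i\subseteq A_i$ of at least $\sqrt\Delta/4$ vertices such that no vertex of $R_i$ has a neighbor of color $0$ or a neighbor in another set $R_j$.
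\end{lem}

\begin{proof}
Demand $i$ is that $R_i$ be found. In an attempt on $Z$, each vertex of $A_i$ with $i\in Z$ volunteers independently with probability $\Delta^{-1/2}$. A volunteer is accepted unless it has an external neighbor that volunteers, has color $0$, or lies in a set $R_j$ from the first attempt. The accepted vertices of $A_i$ form $R_i$ if there are enough of them. The constraints say that in each hard core at most $\Delta/10$ vertices have an external neighbor in the sets created by the attempt.

By Lemma~\ref{lem:classes}(b), the number of external edges from a hard core to volunteers is a sum of independent terms of size at most $\sqrt\Delta/50$ and of total mean at most $\Delta/50$. It rarely exceeds $\Delta/10$. When it does not, the constraint holds, and at least $|A_i|-\Delta/5-2\Delta^{0.9}\ge3\Delta/4$ vertices of $A_i$ would be accepted if they volunteered. It is rare that fewer than $\sqrt\Delta/4$ of them do.
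\end{proof}

We can now color $H'$.

\medskip\noindent{\bf Step 1.} Apply Lemma~\ref{lem:slack}. The vertices colored here keep their colors until Step~6.

\medskip\noindent{\bf Step 2.} Let $Q_i$ be the set of ordinary colors outside $Q$ that are not yet used on $K_i$, so that $|Q_i|\ge0.996\Delta$. Since $|A_i|\ge c-|Q|$, we can choose a set $U_i$ of $|Q_i|$ uncolored vertices of $A_i$. By Lemma~\ref{lem:slack}(b), each color is unblocked at $0.005\Delta$ or more of them. Apply Lemma~\ref{lem:match}. Each ordinary color outside $Q$ now appears exactly once on each clique $K_i$.

\medskip\noindent{\bf Step 3.} Give each uncolored easy vertex the list of its unblocked ordinary colors outside $P\cup Q$. In the subgraph induced by these vertices, the slack is at least
\[
c-1-0.003\Delta-0.99\Delta-9\Delta^{0.85}\ge\Delta/200.
\]
Solve this instance. Whenever an easy vertex takes a color, uncolor the core vertex of its clique that had this color. The coloring is again proper, and each ordinary color outside $Q$ still appears exactly once on each clique.

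\medskip\noindent{\bf Step 4.} Let $U_i$ be the set of uncolored non-hard vertices of $K_i$; they all lie in $A_i$. If $K_i$ is hard then $|U_i|=|Q|$, and we put $Q_i=Q$. Otherwise $|Q|-9\Delta^{0.85}\le|U_i|\le|Q|+1$, and we take any $Q_i\subseteq Q\cup\{0\}$ of size $|U_i|$. These colors have not been used anywhere, so Lemma~\ref{lem:match} applies. After it, the hypothesis of Lemma~\ref{lem:reservoir} holds, and we compute the sets $R_i$.

\medskip\noindent{\bf Step 5.} Color the remaining sparse vertices with ordinary colors. The slack at $v$ is at least $c-1-|N_v|$ plus the number of colors repeated in $N_v$. This is at least $\sqrt\Delta$, by Lemma~\ref{lem:slack}(a) if $v$ is needy, and by definition if it is not.

\medskip\noindent{\bf Step 6.} Only the hard vertices are now uncolored. For a hard clique $K_i$ with hard vertex $h_i$, put
\[
Y_i^0=\{h_i\},\qquad Y_i^1=K_i\setminus\{h_i\},\qquad Y_i^2=A_i,\qquad Y_i^3=R_i.
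\]
We make three moves. Before move $j$, the coloring is proper, each hard clique has exactly one uncolored vertex, its \emph{hole}, the hole lies in $Y_i^{j-1}$, and the rest of the clique has ordinary colors.

In move $j$, a hole that already lies in $Y_i^j$ does nothing. Every other hole receives the list of its unblocked colors among the $|Y_i^j|$ distinct colors of $Y_i^j$. In the subgraph induced by these holes, the slack at a hole is at least $|Y_i^j|$ minus its number of external neighbors. By Lemma~\ref{lem:classes}, for $j=1,2,3$ this is at least
\[
(c-1)-(c-1-\delta)=\delta,\qquad|A_i|-0.99\Delta\ge\Delta/200,\qquad\frac{\sqrt\Delta}4-\frac{\sqrt\Delta}{50}\ge\frac{\sqrt\Delta}5,
\]
respectively. Solve this instance, and in each clique concerned uncolor the vertex of $Y_i^j$ whose color was taken. That vertex is the new hole.

After the third move each hole lies in its set $R_i$. No vertex has received color $0$ since Step~4, so by Lemma~\ref{lem:reservoir} we can give color $0$ to all the holes. This completes the coloring of $H'$.

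\medskip

The algorithm consists of four steps done in two attempts and five instances of list coloring, and each of its rounds costs $O(\rho)$ rounds of $G$. Parts (i) and (iii) of Theorem~\ref{thm:main} follow from Lemma~\ref{lem:two} and Theorem~\ref{thm:list}.

For (ii), let $\Delta\ge\log^{30}n$ and $\ell=\log^8n$. All the instances of list coloring have slack at least $\ell$, except possibly the first move of Step~6. Call a hard class \emph{tight} if it has more than $c-1-\ell$ external edges. In that move we color the tight classes first, after which the others form an instance of slack $\ell$.

If there is a tight class $B$, then $\delta<\ell$, and so $k\ge\sqrt\Delta/2>\ell$. The elements of $B$ are cells of $G$. By Lemmas~\ref{lem:cells}(b) and~\ref{lem:classes}(a), counting the external edges of $B$ gives
\[
c-1-\ell<|B|(k+1)-\delta\sum_{y\in B}w(y).
\]
As $|B|\le k+1$ and $(k+1)^2<c-1$, this forces $|B|=k+1$ and $\sum_{y\in B}w(y)<\ell/\delta$. Any singleton $u$ of the same dense set is adjacent to all of $B$ and has degree at least $\Delta-1$, so $w(u)\le1$. Hence $u$ and the cells of $B$ together induce a subgraph of $G$ of diameter $O(\ell/\delta)$. A round of communication among tight classes thus costs only $O(\ell/\delta)$ rounds of $G$. By Theorem~\ref{thm:list} they can be colored w.h.p.\ in $O(\ell\log n/\delta)=O(k/\delta)=O(\rho)$ rounds. This proves (ii), and completes the proof of Theorem~\ref{thm:main}.\hfill$\Box$

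\subsection{Relation to earlier proofs}

Several ingredients above are due to Molloy and Reed~\cite{MR14}: reducers, the contraction of a well-chosen coloring of each dense set, the edges added between heavy vertices, and the random generation of repeated colors. Nested reducers were used for lower bounds in~\cite{BE19}. Coloring a clique by a matching in random lists goes back to Assadi, Chen and Khanna~\cite{ACK19}, and a related subsampling of cliques appears in~\cite{FHJM26}. Making a second attempt with fresh randomness after shattering follows~\cite{HMP24,FHJM26}. In Section~\ref{sec:lll}, viewing a run of an algorithm as a new instance comes from~\cite{CP19,FG17}, and locally sparse sets of dangerous events are also central in~\cite{FGHMN26}.

The new ingredients are the reserved colors $Q$ and $0$ with the moves of Steps~3 and~6, the simultaneous contraction of cells, and Lemma~\ref{lem:balance} with its use in the freezing procedure. The reserved colors replace both the iterated semi-random process of~\cite{MR14} and its sequential treatment of near-reducers. In particular, our proof does not rely on the coloring theorem of~\cite{MR14}.

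\section{Concluding remarks}\label{sec:conc}

The proof shows that for $\delta\ge1$, the graph $G$ is $c$-colorable if and only if the dense sets of $H$ are. So $c$-colorability can be tested deterministically in $O(\rho)=O(\sqrt\Delta)$ rounds, compared with the $O(\Delta^{5/2})$ rounds noted in~\cite{BE19} for $c=\Delta-k_\Delta$. The graph $G^*$ in the proof of Theorem~\ref{thm:sharp} shows that $\Omega(\rho)$ rounds are needed.

\medskip

By the reduction of Chang and Pettie~\cite{CP19}, Theorem~\ref{thm:lll} applies to every locally checkable labeling problem on graphs of bounded degree whose randomized complexity is $o(\log n)$. All such problems can be solved in $(\log\log n)^{1+o(1)}$ rounds w.h.p., and in $(\log n)^{1+o(1)}$ rounds deterministically.

\medskip

Our deterministic algorithm for the Local Lemma exceeds $\log n$ rounds by a factor $2^{(\log\log\log n)^{O(1)}}$. An algorithm with $O(\log n)$ rounds would give the exact deterministic complexity of $c$-coloring for fixed $\Delta$, but removing this factor entirely seems to need another idea. When $\Delta$ grows with $n$ but stays below $\log^{30}n$, a gap also remains between the randomized bounds of Theorem~\ref{thm:main}(i) and Theorem~\ref{thm:sharp}.

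\end{document}
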